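\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{{\bf Z}^d}
\newcommand{\E}{{\bf E}}
\newcommand{\Pp}{{\bf P}}
\newcommand{\CC}{{\cal C}}
\newcommand{\EE}{{\cal E}}
\newcommand{\FF}{{\cal F}}
\newcommand{\GG}{{\cal G}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\title{Free field fluctuations in the reinforced random walk model on ${\bf Z}^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the linearly reinforced random walk and the vertex-reinforced jump process on $\Z$, $d\geq3$. At every weight for which the walk is transient, we show that the logarithm of its random environment converges, after rescaling, to the Gaussian free field. The same field governs every smooth local observable and the visit frequencies of the walk in a large finite domain. We also find the exact decay of the probability that the walk ever visits a distant vertex.
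\end{abstract}

\section{Introduction.}
Let $d\geq 3$ and give each edge of $\Z$ the initial weight $a>0$. A walk starts at $0$. At each step it crosses an incident edge, chosen with probability proportional to its current weight, and that weight then increases by $1$. This is the {\em linearly reinforced random walk} (LRRW). The {\em vertex-reinforced jump process} (VRJP) with weight $W>0$ jumps from $x$ to a neighbor $y$ at rate $W(1+\ell_y)$, where $\ell_y$ is the time already spent at $y$.

The LRRW is due to Coppersmith and Diaconis (see Diaconis (1988)). On trees, Pemantle (1988) found a phase transition. In the transient phase, Collevecchio (2006) and Aidekon (2008) studied the speed, and Zhang (2012), whose parameter $c$ equals $1+1/a$, studied the deviations from it. These works rest on the independence available on a tree. On $\Z$, the LRRW is recurrent for small $a$ (Angel, Crawford, and Kozma (2014); Sabot and Tarr\`es (2015)) and transient for large $a$ (Disertori, Sabot, and Tarr\`es (2015)). Poudevigne (2024) showed that both models have a single transition. The environment on $\Z$ is not independent, and our aim is to determine its correlations in the whole transient phase.

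For a finite $\Lambda\subset\Z$, the {\em wired graph} is obtained by gluing all vertices outside $\Lambda$ into one vertex $\partial$. Sabot and Tarr\`es (2015) showed that on this graph either model, started at $\partial$, moves as a random walk in the conductances $W_{xy}e^{u_x+u_y}$. The $W_{xy}$ are independent Gamma$(a,1)$ variables for the LRRW and are equal to $W$ for the VRJP. Given these weights, $u=u^\Lambda$ vanishes outside $\Lambda$ and has density
$$(2\pi)^{-|\Lambda|/2}\exp\Big(-\sum_{xy}W_{xy}(\cosh(u_x-u_y)-1)-\sum_x u_x\Big)\Big(\sum_T\prod_{xy\in T}W_{xy}e^{u_x+u_y}\Big)^{1/2},\eqno(1.1)$$
where $T$ runs over the spanning trees. Starting the walk at $0$ multiplies the density by $e^{u_0}$.

The law (1.1) is the $H^{2|2}$ sigma model. For large $W$, Disertori, Spencer, and Zirnbauer (2010) bounded its two-point function above and below, in an averaged sense, by free Green functions. Sabot and Zeng (2019) constructed all the $u^\Lambda$ on one probability space. As $\Lambda\uparrow\Z$, they converge to a finite stationary field $u$ if the walk is transient, and to $-\infty$ otherwise. Free field limits are known for gradient models (Naddaf and Spencer (1997); Biskup and Spohn (2011)), and free field correlations are known for the $H^{0|2}$ model at low temperature (Bauerschmidt, Crawford, and Helmuth (2024)). We prove a free field limit for (1.1), assuming only transience.

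A {\em local observable} is a function $F(W,u)$ of finitely many coordinates, with bounded first and second derivatives in $u$ and with $\E F(W,0)^2<\infty$. Put
$$F'=\sum_y{\partial F\over\partial u_y}\quad\mbox{and}\quad b_F=\E F'(W,u).$$
Let $F^\Lambda_x$ be the translate of $F$ to $x$, evaluated at $(W,u^\Lambda)$, where $u^{\Z}=u$. Let $\Omega$ be ${\bf R}^d$ or a bounded Lipschitz domain containing $0$, and let $\Lambda_r=r\Omega\cap\Z$. For $f\in C_c^\infty(\Omega)$, set
$$Z_r(f,F)=r^{-(d+2)/2}\sum_xf(x/r)\big(F_x^{\Lambda_r}-\E F(W,u)\big),\qquad \sigma^2(f)=\la f,(-\Delta_\Omega)^{-1}f\ra,$$
where $\Delta_\Omega$ is the Dirichlet Laplacian.\\

{\bf Theorem 1.} {\em Suppose that the LRRW or the VRJP on $\Z$ is transient. There is $\kappa\in(0,\infty)$, depending only on the model, its weight, and $d$, such that for all $\Omega$, $f$, and $F$,
$$Z_r(f,F)\rightarrow N\big(0,\,b_F^2\,\sigma^2(f)/\kappa\big)\mbox{ in law as }r\rightarrow\infty.$$
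This also holds for the environment of the walk started at $0$. Moreover, $Z_r(f,F)-b_FZ_r(f,u_0)\rightarrow0$ in $L^1$.}\\

Thus $u$ scales to the Gaussian free field with covariance $(-\kappa\Delta_\Omega)^{-1}$, and each local observable scales to a multiple of the same field. This field can be read from one trajectory. Run the LRRW from $0$ on the wired graph of $\Lambda_r$. Let $\pi(x)$ be the limiting fraction of time spent at $x$, and let $E_r$ be the degree of $\partial$.\\

{\bf Theorem 2.} {\em If the LRRW on $\Z$ is transient, there is $\gamma=\gamma(a,d)$ such that, for bounded $\Omega$ and $f\in C_c^\infty(\Omega)$,}
$$r^{-(d+2)/2}\sum_xf(x/r)\Big(\log{E_r\pi(x)\over\pi(\partial)}-\gamma\Big)\rightarrow N\big(0,\,4\sigma^2(f)/\kappa\big)\mbox{ in law.}$$

We also obtain pointwise asymptotics. Let $c_d|x|^{2-d}$ be the Green function of $-\Delta$ on ${\bf R}^d$.\\

{\bf Theorem 3.} {\em If the LRRW or the VRJP on $\Z$ is transient, there is $\lambda\in(0,\infty)$ such that, as $|x|\rightarrow\infty$,
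$$\Pp(\mbox{the walk ever visits }x)\sim\lambda|x|^{2-d}.$$
For the VRJP, in addition, ${\rm Cov}(e^{u_0},e^{u_x})\sim\kappa^{-1}c_d|x|^{2-d}$.}\\

{\bf Remark 1.} As far as we know, Theorems 1 and 2 are new even for large weights. Sabot and Zeng (2019) proved an invariance principle for the walks at large weights. For the VRJP, Rapenne (2022) proved uniform integrability of $e^{u_0^\Lambda}$ in the transient phase. Berger, Legrand, Poudevigne, and Sabot (2025) bounded all its moments for $d\geq4$ above a slab threshold. We need moments in the whole phase, so we derive them in Section 3.\\

{\bf Remark 2.} Obtaining a free field from homogenization is an idea of Naddaf and Spencer. Our linearization, Lemma 5.3, is analogous to the Boltzmann--Gibbs principle of Brox and Rost (1984). We also borrow the Moser iteration of Andres, Deuschel, and Slowik (2015), the restriction to a good cluster as in Barlow and Deuschel (2010), and an averaging argument of Delmotte and Deuschel (2005).\\

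{\bf Remark 3.} We do not obtain large deviation rates on $\Z$, and the proofs say nothing about the recurrent phase.

\section{Preliminaries.}
We write $B_R(x)=(x+[-R,R]^d)\cap\Z$ and $B_R=B_R(0)$. Constants $C$ never depend on a scale or a location.

Let $A_w$ be inverse Gaussian with mean $1$ and variance $1/w$. We use
$$\E A_wh(1/A_w)=\E h(A_w),\qquad \E e^{-swA_w/2}=e^{-w(\sqrt{1+s}-1)},\eqno(2.1)$$
and $\E(A_w^p+A_w^{-p})\leq C_p(1+w^{-p})$ for $p>0$.

Given $W$, there is a positive field $\beta$ such that, for finitely supported $s\geq0$,
$$\E(e^{-\la s,\beta\ra}\mid W)=\prod_x(1+s_x)^{-1/2}\exp\Big(-\sum_{xy}W_{xy}\big(\sqrt{(1+s_x)(1+s_y)}-1\big)\Big).\eqno(2.2)$$
The matrix $H=2\beta-W$ is positive definite on each finite $\Lambda$. Let $G^\Lambda$ be the inverse of its restriction to $\Lambda$, extended by zero. Put $\eta^\Lambda_x=\sum_{y\notin\Lambda}W_{xy}$. Let $\psi^\Lambda=G^\Lambda\eta^\Lambda$ on $\Lambda$ and $\psi^\Lambda=1$ elsewhere. Then $u^\Lambda=\log\psi^\Lambda$. Let $\FF_\Lambda$ be generated by $\beta_\Lambda$ and the weights of the edges meeting $\Lambda$.

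Parts (a)--(c) below come from Sabot, Tarr\`es, and Zeng (2017) and Sabot and Zeng (2019). Part (d) is due to Poudevigne (2024). The finite-volume statements hold on any finite connected weighted graph with a marked vertex $\partial$.\\

{\bf Lemma 2.1.} {\em (a) Each $\beta_x$ has all moments. The fields $\FF_A$ and $\FF_B$ are independent if ${\rm dist}(A,B)\geq2$. The entry $G^\Lambda(x,y)$ is the sum of $\prod W_e/\prod2\beta_z$ over paths from $x$ to $y$ in $\Lambda$. As $\Lambda$ grows, $G^\Lambda$ increases, also as a quadratic form, to a finite kernel $G$.

(b) Given $W$ and a finitely supported $\mu\geq0$,
$$M^\Lambda(\mu)=\exp\big(-\la\mu,\psi^\Lambda-1\ra-\la\mu,G^\Lambda\mu\ra/2\big)$$
and $\psi_x^\Lambda$ are martingales in $\Lambda$ with mean one. Tilting the law of $\beta_\Lambda$ by $M^\Lambda(\mu)$ replaces the boundary weights $\eta^\Lambda$ by $\eta^\Lambda+\mu$. By (2.2), this adds independent nonnegative variables to $\beta_\Lambda$.

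(c) For $\Gamma\subset\Lambda$ and $U=\Lambda\setminus\Gamma$, let $\check\eta=(\eta^\Lambda+WG^U\eta^\Lambda)1_\Gamma$ and $w_\Gamma=\sum_x\check\eta_x$. On $\Gamma$ we have $\psi^\Lambda=G^\Lambda\check\eta$ and $\E(\psi^\Lambda\mid W,\beta_U)=1$. If $\Gamma=\{x\}$, the conditional law of $\psi_x^\Lambda$ is that of $A_{w_x}$. Gluing $\Gamma$ into one vertex does not change the law of $w_\Gamma$.

(d) For convex $h$, $\E(h(\psi_x^\Lambda)\mid W)$ is nonincreasing in each weight.}\\

On a finite graph, consider the process that jumps from $x$ to $y$ at rate $W_{xy}e^{T_x+T_y}$, where $T_x$ is the time spent so far at $x$. It is a time change of the VRJP. Averaged over Gamma weights, it is the LRRW that crosses each incident edge at a rate equal to its current weight (Sabot and Tarr\`es (2015), Theorem 1).\\

{\bf Lemma 2.2.} {\em Start this process at $o$, and let $T$ be the time it spends at $o$ before hitting $\partial$. Then $\Pp(T>t)=\E\exp(-(e^t-1)w_o)$.}\\

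{\bf Proof.} Measure the time at each $x$ by $e^{2T_x}-1$. By Theorem 2 of Sabot and Tarr\`es (2015), the process becomes a mixture of Markov processes with rates $W_{xy}\psi_y/(2\psi_x)$, where the law of $\psi$ is tilted by $\psi_o$. For such a Markov process the time at $o$ is exponential with mean $2G(o,o)=2\psi_o/w_o$. Hence, with $s=e^{2t}-1$,
$$\Pp(T>t)=\E\,\psi_o\exp(-sw_o/(2\psi_o)).$$
Now use Lemma 2.1(c) and (2.1). $\Box$\\

From now on the walk is transient. Then $\psi^\Lambda\rightarrow\psi=e^u>0$ a.s.\ and $H\psi=0$ (Sabot and Zeng (2019)). By (2.1), $\E(\psi_0^\Lambda;\psi_0^\Lambda>t)=\Pp(\psi_0^\Lambda<1/t)$, so the convergence also holds in $L^1$. It follows that $\E(\psi_0\mid W)=1$, and that the reinforced walk on $\Z$ is the walk in the conductances
$$c_{xy}=W_{xy}\psi_x\psi_y$$
under the measure $\psi_0\,d\Pp$.

Put $c_x=\sum_yc_{xy}=2\beta_x\psi_x^2$ and $\EE(v)=\sum_ec_e|\nabla v(e)|^2$. The word {\em harmonic} refers to this network. Its Green functions are
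$$g^\Lambda(x,y)=G^\Lambda(x,y)/(\psi_x\psi_y)\quad\mbox{and}\quad g=\lim g^\Lambda.$$
The ratio $\psi^\Lambda/\psi$ is harmonic in $\Lambda$.

\section{Moments of $\psi$.}
{\bf Lemma 3.1.} {\em For each $p>0$ there is $N$ such that $\limsup_{\Lambda\uparrow\Z}\E w_\Gamma^{-p}<\infty$ for every finite $\Gamma$ with $|\Gamma|\geq N$.}\\

{\bf Proof.} First let $\Lambda\uparrow\Z$ and then let $|\Gamma|\rightarrow\infty$. Put $\mu=1_\Gamma/|\Gamma|$. We can approximate $\psi_0$ in $L^1$ by bounded $\FF_{B_R}$-measurable variables. So Lemma 2.1(a) gives $\la\mu,\psi^\Lambda\ra\rightarrow1$ in $L^1$, uniformly in the shape of $\Gamma$. Since $\E M^\Lambda(\mu)=1$, it follows that $\la\mu,G^\Lambda\mu\ra\rightarrow0$ in probability. By the Cauchy--Schwarz inequality,
$$\la\mu,\psi^\Lambda\ra^2\leq\la\mu,G^\Lambda\mu\ra\,\la\check\eta,\psi^\Lambda\ra.$$
The last factor therefore tends to infinity in probability. So does $w_\Gamma$, which is its conditional mean.

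Let $\theta(w)=\E|A_w-1|$. This function is positive and continuous, tends to $2$ at $0$, and has order $w^{-1/2}$ at infinity. Thus $e^{-w}\leq C\theta(w)$. Choose $N$ so that $C\E\theta(w_\Gamma)\leq2^{-p-1}$ for $|\Gamma|\geq N$ and all large $\Lambda$. Glue $\Gamma$ into a vertex $o$. Since $\E\theta(w_o)=\E|\psi_o-1|$, Lemmas 2.1(d) and 2.2 give
$$\Pp(T>\log2)\leq2^{-p-1}\eqno(3.1)$$
for the original initial weights and for all larger ones.

When the time spent at $o$ reaches $j\log2$, the process is at $o$, and it continues as the same model with larger initial weights. For the LRRW these are its current weights. For the VRJP they are $We^{T_x+T_y}$. Iterating (3.1), we get
$$\E e^{-(2^n-1)w_\Gamma}=\Pp(T>n\log2)\leq2^{-(p+1)n}.$$
Hence $\Pp(w_\Gamma\leq2^{-n})\leq e\,2^{-(p+1)n}$, which proves the lemma. $\Box$\\

Small Gamma weights create traps, so we restrict attention to a good set. Call a vertex {\em good} if all its edges have $W_e\geq\epsilon_0$. For small $\epsilon_0$, the Peierls argument and the connectivity of boundaries (Tim\'ar (2013)) give the following. The good vertices have a unique infinite cluster $\CC$. Call the $\ell^\infty$-connected components of its complement {\em holes}. The diameter of the hole containing a given vertex has an exponential tail, and the outer $\ell^\infty$-boundary of each hole is a connected subset of $\CC$. For the VRJP we take $\CC=\Z$.

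A family of random variables is {\em tame} if its moments of every order are bounded uniformly in scale and location. Products and averages of tame variables are tame. We write $K$ for tame variables, which may change from line to line.\\

{\bf Lemma 3.2.} {\em Uniformly in $\Lambda$, including $\Lambda=\Z$, the variables
$$u_0^\Lambda\quad\mbox{and}\quad\big(\psi_0^\Lambda+1/\psi_0^\Lambda+G^\Lambda(0,0)\big)1_{\{0\in\CC\}}$$
are tame. Also, $\E\psi_0^{1+s}<\infty$ for some $s>0$.}\\

{\bf Proof.} Let $\Gamma$ be a self-avoiding path of $N$ vertices from $0$. By Lemma 2.1, $w_\Gamma$ is a sum over paths that leave $\Gamma$ and exit $\Lambda$ without returning to $\Gamma$. Prefixing the segment of $\Gamma$ from $0$ maps these injectively to paths counted in $w_0$. Therefore
$$w_0\geq w_\Gamma\prod_{e\subset\Gamma}(W_e\wedge1)\prod_{x\in\Gamma}(1+2\beta_x)^{-1},\eqno(3.2)$$
where $e$ runs over the edges of the path. If $0\in\CC$, one of the finitely many such paths has all its weights at least $\epsilon_0$. By Lemma 3.1 and H\"older's inequality, every moment of $w_0^{-1}1_{\{0\in\CC\}}$ stays bounded as $\Lambda\uparrow\Z$. Using one fixed path, we also see that $\E w_0^{-s}$ stays bounded for small $s>0$.

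Now $\psi_0^\Lambda$ has conditional law $A_{w_0}$, and $G^\Lambda(0,0)=\psi_0^\Lambda/w_0$. This proves the claims for large $\Lambda$, where we use $\E(\psi_0^\Lambda)^{1+s}=\E(\psi_0^\Lambda)^{-s}$ to control $u_0^\Lambda$. Smaller $\Lambda$ follow from Jensen's inequality and the monotonicity of $G^\Lambda$. The case $\Lambda=\Z$ follows from Fatou's lemma. $\Box$\\

{\bf Lemma 3.3.} {\em Let $\mu\geq0$ be bounded, $W$-measurable, and supported on the part of $\CC$ in a fixed finite set. For $A\subset\Lambda$, put $X=\la\mu,\psi^\Lambda-\psi^A\ra$ and $S=\la\mu,(G^\Lambda-G^A)\mu\ra$. Then $\E X^2=\E S$ and $\E X^{2k}\leq C_k\E S^k$ for all integers $k\geq1$. The case $\Lambda=\Z$ is allowed.}\\

{\bf Proof.} For finite $\Lambda$ and $t\geq0$, Lemma 2.1(b) gives $\E(e^{-tX-t^2S/2}\mid W,\beta_A)=1$. Under this conditioning $X$ is bounded below, so we may differentiate $2k$ times at $t=0$. This expresses $\E X^{2k}$ as a fixed linear combination of $\E X^{2k-2j}S^j$, $1\leq j\leq k$. All these terms are finite by Lemma 3.2, and H\"older's inequality gives the claim. Lemma 3.2 also allows the limit $\Lambda\uparrow\Z$. $\Box$

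\section{Estimates for harmonic functions.}
For $x\in\CC$, let $N_x=\{x\}$ and $\phi(x)=x$. Otherwise, let $N_x$ be the hole of $x$ together with its outer boundary, and let $\phi(x)$ be the lexicographically first vertex of that boundary. For an edge $e=xy$, put $N_e=N_x\cup N_y$. Then $N_e\cap\CC$ is connected. Let ${\rm osc}_e(v)$ be the oscillation of $v$ on it.

For an edge $e'\subset\CC$, let $n_{e'}$ count the edges $e$ with $e'\subset N_e$. By Lemma 3.2, $L_e=\sum_{e'\subset N_e\cap\CC}n_{e'}/c_{e'}$ is tame. The Cauchy--Schwarz inequality gives
$$\sum_e{\rm osc}_e(v)^2/L_e\leq\EE(v).\eqno(4.1)$$
Let $\GG_R$ be the event that $R\geq10^6$ and every $N_x$ with $x\in B_{2R}$ has diameter at most $\sqrt R$. Then $\Pp(\GG_R^c)$ decays faster than any power of $R$. Put $q=2d/(d-1)$.\\

{\bf Lemma 4.1.} {\em There are tame $K$ and $L_x$, not depending on $v$, with the following properties. If $v$ vanishes outside $B_{2R}$, then
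$$\Big(R^{-d}\sum_{\CC}|v|^q\Big)^{2/q}\leq KR^{2-d}\EE(v).\eqno(4.2)$$
On $\GG_R$, if $v$ is harmonic in $B_R$, then}
$$\max_{\CC\cap B_{R/2}}|v|\leq K\Big(R^{-d}\sum_{\CC\cap B_R}|v|^q\Big)^{1/q},\eqno(4.3)$$
$$\sum_{e\subset B_{R/4}}|\nabla v(e)|^2/L_e\leq CR^{-2}\sum_{x\in\CC\cap B_{R/2}}L_xv_x^2.\eqno(4.4)$$

{\bf Proof.} Apply the Sobolev inequality $\|h\|_q\leq C\|\nabla h\|_{2d/(d+1)}$ on $\Z$ to $h=v\circ\phi$. By (4.1) and H\"older's inequality,
$$\|\nabla h\|_{2d/(d+1)}^2\leq\EE(v)\Big(\sum_{e:\,N_e\cap B_{2R}\neq\emptyset}L_e^d\Big)^{1/d}\leq KR\,\EE(v).$$
This is (4.2).

Next let $h$ be harmonic, or nonnegative and subharmonic, in $B_R$. For $\chi$ supported in $B_R$, summation by parts gives
$$\EE(\chi h)\leq\sum_{xy}c_{xy}h_xh_y(\chi_x-\chi_y)^2.$$
Let $s<s'\leq R$ with $s'-s\geq10\sqrt R$. Take $\chi=\chi_0\circ\phi$, where $\chi_0$ decreases linearly from $1$ to $0$ across the middle third of $B_{s'}\setminus B_s$. On $\GG_R$, $\chi$ equals $1$ on $B_s$ and $0$ outside $B_{s'}$. It is constant on each hole, so every contributing edge meets $\CC$ and has tame conductance. On a hole, $|h|$ is bounded by its maximum on the boundary. Hence, for a tame field $L_x$,
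$$\EE(\chi h)\leq(s'-s)^{-2}\sum_{x\in\CC\cap B_{s'}}L_xh_x^2.\eqno(4.5)$$
Take $h=v$, $s=R/3$, and $s'=R/2$. The maximum principle gives $|\nabla v(e)|\leq{\rm osc}_e(\chi v)$ for $e\subset B_{R/4}$. So (4.4) follows from (4.1) and (4.5).

For (4.3), fix $\tau>1$ with $q/\tau>2$. Put $s_j=(1+2^{-j})R/2$ and
$$a_j=\Big(R^{-d}\sum_{\CC\cap B_{s_j}}|v|^{q\tau^j}\Big)^{1/(q\tau^j)}.$$
Apply (4.2), (4.5), and H\"older's inequality with $h=|v|^{\tau^{j+1}}$. As long as $s_j-s_{j+1}\geq10\sqrt R$, we obtain
$$a_{j+1}\leq(2^jK)^{\tau^{-j-1}}a_j,$$
with the same $K\geq1$ for all $j$. Let $J$ be the first index at which this condition fails. Then $a_J\leq CK^{1/(\tau-1)}a_0$. Since $2^J\geq\sqrt R/40$, the maximum in (4.3) is at most $R^{d/(q\tau^J)}a_J\leq Ca_J$. $\Box$\\

For a finitely supported $\nu$, define the seminorm
$$\|\nu\|_A^2=\la\nu,(g-g^A)\nu\ra.$$
It decreases as $A$ grows. The map $x\mapsto\delta_x$ into the associated Hilbert space is harmonic in $A$.\\

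{\bf Lemma 4.2.} {\em We have $\|\delta_x\|_{B_R}^2\leq KR^{2-d}$ for all $x\in\CC\cap B_{R/2}$. On $\GG_R$, this also holds for all $x\in B_{R/3}$.}\\

{\bf Proof.} The function $v=(g^{B_{2R}}-g^{B_R})\delta_x$ is harmonic in $B_R$, vanishes outside $B_{2R}$, and satisfies $\EE(v)=v(x)$. On $\GG_R$, (4.2) and (4.3) give $v(x)^2\leq KR^{2-d}v(x)$. Off $\GG_R$, use $v(x)\leq\sum_{y\in\CC\cap B_R}g(y,y)$. By Lemma 3.2, this sum times $R^{d-2}1_{\GG_R^c}$ is tame. Summing over the scales $R,2R,4R,\ldots$ proves the first claim. The second follows from the maximum principle. $\Box$\\

{\bf Lemma 4.3.} {\em Let $\epsilon>0$, $A\supset B_R$, and $D=u^A-u$. Outside an event whose probability is $O(R^{-k})$ for every $k$, uniformly in $A$,}
$$\max_{B_{R/4}}|D|\leq R^{1-d/2+\epsilon}\quad\mbox{and}\quad\sum_{e\subset B_{R/4}}|\nabla D(e)|^2\leq R^{\epsilon}.$$

{\bf Proof.} The function $V=\psi^A/\psi-1$ is harmonic in $B_R$. By Lemmas 3.2, 3.3, and 4.2, the variables $R^{d/2-1}V_x1_{\{x\in\CC\}}$, $x\in B_{R/2}$, are tame. Outside an event as in the statement, $\GG_R$ holds and all of these variables, as well as the $L_e$ and $L_x$ in $B_R$, have absolute value at most $R^{\epsilon'}$. Here $\epsilon'>0$ is as small as we like. The maximum principle and (4.4) now give both bounds for $V$, with a smaller $\epsilon$. They pass to $D=\log(1+V)$. $\Box$

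\section{Proof of Theorem 1.}
Put $m_x=\psi_x1_{\{x\in\CC\}}$ and $\rho=\Pp(0\in\CC)=\E m_0$. Define
$$\mu_r(x)=\rho^{-1}r^{-(d+2)/2}f(x/r)1_{\{x\in\CC\}},$$
$$\Psi_r(f)=\la\mu_r,\psi^{\Lambda_r}-1\ra,\qquad Q_r(f)=\la\mu_r,G^{\Lambda_r}\mu_r\ra.$$
We first show that $\Psi_r(f)$ is asymptotically Gaussian. We then compare it with $Z_r(f,F)$.\\

{\bf Lemma 5.1.} {\em There is $\kappa\in(0,\infty)$ such that $Q_r(f)\rightarrow\sigma^2(f)/\kappa$ in probability for all $\Omega$ and $f$. The variables $Q_r(f)$ are tame.}\\

{\bf Proof.} Watch the walk in the conductances $c$ only when it is in $\CC$. The environment seen from this walk is reversible under the probability measure proportional to $c_01_{\{0\in\CC\}}d\Pp$. It is ergodic, because $\Pp$ is ergodic and the walk is irreducible. The steps are square integrable, because $c_01_{\{0\in\CC\}}$ and the diameters of the holes are tame.

Under these conditions, the quenched law of the diffusively rescaled walk converges in probability to a Brownian motion with a deterministic, possibly zero, covariance (Kipnis and Varadhan (1986); De Masi, Ferrari, Goldstein, and Wick (1989)). Give the walk exponential holding times of mean $m_x/c_x$ and call the result $X_t$. By the ergodic theorem and lattice symmetry, $X_{r^2t}/r$ converges in the same sense to the Brownian motion with generator $(\kappa/\rho)\Delta$, for some $\kappa\in[0,\infty)$.

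Let $\Omega$ be bounded. Kill $X$ when the underlying walk leaves $\Lambda_r$, and let $P_t$ be the killed semigroup, which is symmetric on $\ell^2(m)$. With $f_r=f(\cdot/r)$,
$$Q_r(f)=\rho^{-2}\int_0^\infty r^{-d}\la f_r,P_{r^2t}f_r\ra_m\,dt.\eqno(5.1)$$
The holes meeting $\Lambda_r$ have diameter $o(r)$ in probability, and $\Omega$ is Lipschitz. So the invariance principle, stationarity, and the ergodic theorem for $m$ give, for each $t$,
$$r^{-d}\la f_r,P_{r^2t}f_r\ra_m\rightarrow\rho\,\la f,e^{t(\kappa/\rho)\Delta_\Omega}f\ra\quad\mbox{in }L^1.\eqno(5.2)$$
By (4.2) and H\"older's inequality, $\sum m_xv_x^2\leq Kr^2\EE(v)$ for $v$ vanishing outside $\Lambda_r$. Hence the left side of (5.2) is at most $Ke^{-t/K}$. This rules out $\kappa=0$, shows that $Q_r(f)$ is tame, and controls the tail of (5.1). The lemma follows for bounded $\Omega$.

Lemma 4.2 gives, for large $\ell$,
$$\la\mu_r,(G-G^{B_{\ell r}})\mu_r\ra\leq K(\ell r)^{2-d}\Big(\sum_x|\mu_r(x)|\psi_x\Big)^2\leq K\ell^{2-d}.\eqno(5.3)$$
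Letting $\ell\rightarrow\infty$ gives the case $\Omega={\bf R}^d$. $\Box$\\

{\bf Lemma 5.2.} {\em Under every probability measure that is absolutely continuous with respect to $\Pp$, $\Psi_r(f)\rightarrow N(0,\sigma^2(f)/\kappa)$ in law.}\\

{\bf Proof.} Let $\Omega$ be bounded, and first let $f\geq0$. Put $v=\sigma^2(f)/\kappa$ and
$$M_r=M^{\Lambda_r}(\mu_r)=\exp(-\Psi_r(f)-Q_r(f)/2).$$
Tilting by $M_r$ increases $\beta$, by Lemma 2.1(b), and so decreases $Q_r(f)$. Therefore
$$\E(M_r;\,Q_r(f)>v+1)\leq\Pp(Q_r(f)>v+1)\rightarrow0.$$
Also, $M_r^2=M^{\Lambda_r}(2\mu_r)e^{Q_r(f)}$, so $\E(M_r^2;\,Q_r(f)\leq v+1)\leq e^{v+1}$. Thus $M_r$ is uniformly integrable along any sequence $r\rightarrow\infty$. If $B$ is finite and ${\cal A}\in\FF_B$ has positive probability, then
$$\E(M_r\mid{\cal A})=\E(M^B(\mu_r)\mid{\cal A})\rightarrow1,\eqno(5.4)$$
because $\mu_r\rightarrow0$ on $B$.

Write a general $f$ as $f_1-f_2$ with nonnegative $f_i\in C_c^\infty(\Omega)$. The pair $(\Psi_r(f_1),\Psi_r(f_2))$ is tight by Lemmas 3.3 and 5.1. By (5.4), any subsequential limit $(\Psi_1,\Psi_2)$ under $\Pp(\cdot\mid{\cal A})$ satisfies
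$$\E e^{-t_1\Psi_1-t_2\Psi_2}=\exp\big(\sigma^2(t_1f_1+t_2f_2)/(2\kappa)\big)\quad\mbox{for }t_1,t_2\geq0.$$
A Laplace transform on an open set determines the law, so the limit is the required Gaussian. Any probability density is an $L^1$ limit of nonnegative combinations of such indicators $1_{\cal A}$. This proves the lemma for bounded $\Omega$. The case $\Omega={\bf R}^d$ follows from (5.3) and Lemma 3.3, applied to $f_1$ and $f_2$. $\Box$\\

{\bf Lemma 5.3.} {\em $\E|Z_r(f,F)-b_F\Psi_r(f)|\leq Cr^{-1/(20d)}$.}\\

{\bf Proof.} Fix $\epsilon=1/(20d)$. Put
$$Y_x^A=F_x^A-b_F\rho^{-1}1_{\{x\in\CC\}}(\psi_x^A-1),\qquad Y_x=Y_x^{\Z},\qquad\xi_x=F'_x-b_Fm_x/\rho,$$
where $F'_x$ is evaluated at $(W,u)$. Then $\E Y_x=\E F(W,u)$ and $\E\xi_x=0$. We must show that
$$\E\Big|\sum_xf_r(x)(Y_x^{\Lambda_r}-\E Y_x)\Big|\leq Cr^{d/2+1-\epsilon}.\eqno(5.5)$$
Choose a power $n$ of $4$ with $n\leq r^{1-2\epsilon}<4n$. Partition $\Z$ into cubes $I$ of side $n$. Let $A(I)=B_{4n}(z_I)$, where $z_I$ is a central vertex of $I$, and write $A(x)=A(I)$ for $x\in I$.

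We begin with the scales below $n$. Suppose that $\|\zeta_x\|_2\leq C$ and
$$\|\zeta_x-\E(\zeta_x\mid\FF_{B_R(x)})\|_2\leq\delta(R)\quad\mbox{for }x\in U.$$
Expand $\zeta_x$ into martingale differences along dyadic $R$. At scale $R$, the differences at $x$ and $y$ are independent when $|x-y|>CR$. Hence
$$\Big\|\sum_{x\in U}(\zeta_x-\E\zeta_x)\Big\|_2\leq C|U|^{1/2}\Big(1+\sum_{R\ {\rm dyadic}}\min(R^d,|U|)^{1/2}\delta(R)\Big).\eqno(5.6)$$

For $\zeta_x=Y_x$ or $\xi_x$, we may take $\delta(R)=CR^{1-d/2+\epsilon}$. To see this, replace $u$ by $u^{B_R(x)}$ using Lemmas 3.2 and 4.3. Then truncate the factor $\psi_x^{B_R(x)}$ at $R$, and replace $\{x\in\CC\}$ by the event that a good path joins $x$ to distance $R$. The last two changes cost $O(R^{-k})$ for every $k$.

For $\zeta_x=Y_x^{A(x)}$, the same $\delta(R)$ works for $R\leq8n$, since $\|Y_x^{A(x)}-Y_x\|_2\leq Cn^{1-d/2+\epsilon}$. For $R>8n$, only the indicator needs to be replaced, so $\delta(R)=O(R^{-k})$. Thus (5.6) gives
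$$\Big\|\sum_xf_r(x)\big(Y_x^{A(x)}-\E Y_x^{A(x)}\big)\Big\|_2\leq Cr^{d/2}n^{1+\epsilon}\leq Cr^{d/2+1-\epsilon},\eqno(5.7)$$
and, for a cube $J$ of side $\ell$,
$$\Big\|\sum_{x\in J}\xi_x\Big\|_2\leq C\ell^{d/2+1+\epsilon}.\eqno(5.8)$$

For the scales above $n$, we claim that for every $A\supset A(I)$,
$$\E\Big|\sum_{x\in I}f_r(x)(Y_x^A-Y_x)\Big|\leq Cn^{d/2+3/4+2\epsilon}.\eqno(5.9)$$
Let $D=u^A-u$. Since $Y_x^A-Y_x$ is tame, we may work on the event of Lemma 4.3 for the box $A(I)$. There Taylor's formula gives
$$Y_x^A-Y_x=D_x\xi_x+O\Big((1+m_x)n^{2-d+2\epsilon}+\sum_{e:\,{\rm dist}(e,x)\leq C}|\nabla D(e)|\Big).$$
The error terms contribute at most $C(n^{2+2\epsilon}+n^{d/2+\epsilon})$ to (5.9), which is small enough because $d\geq3$.

Put $h=f_rD$. On $I$ we have $|h|\leq Cn^{1-d/2+\epsilon}$ and $\|\nabla h\|_{\ell^2(I)}\leq Cn^\epsilon$. Divide $I$ into cubes $J$ of side $\ell=\sqrt n$, and let $\bar h$ be the average of $h$ on each. The Poincar\'e inequality on these cubes gives
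$$\Big|\sum_Ih\xi\Big|\leq\Big|\sum_I(h-\bar h)\xi\Big|+\Big|\sum_I\bar h\xi\Big|\leq C\ell n^\epsilon\|\xi\|_{\ell^2(I)}+Cn^{1-d/2+\epsilon}\sum_J\Big|\sum_{x\in J}\xi_x\Big|.$$
By (5.8), the right side has expectation at most
$$Cn^{d/2+1/2+\epsilon}+Cn^{d/2+1+\epsilon}\ell^{1-d/2+\epsilon}.$$
This proves (5.9).

At most $C(r/n)^d\leq Cr^{1/10}$ cubes $I$ meet the support of $f_r$. For large $r$ they all satisfy $A(I)\subset\Lambda_r$. With $A=A(x)$, write
$$Y_x^{\Lambda_r}-\E Y_x=(Y_x^{\Lambda_r}-Y_x)-(Y_x^A-Y_x)+\E(Y_x^A-Y_x)+(Y_x^A-\E Y_x^A).$$
By (5.9), the first three terms contribute at most $Cr^{d/2+17/20+2\epsilon}$ to (5.5). The last is covered by (5.7). Since $3\epsilon\leq1/20$, (5.5) follows. $\Box$\\

{\bf Proof of Theorem 1.} Lemmas 5.2 and 5.3 give the Gaussian limit under both $\Pp$ and $\psi_0\,d\Pp$. The environment of the walk started at $0$ has law $\psi_0^{\Lambda_r}d\Pp$, and $\psi_0^{\Lambda_r}\rightarrow\psi_0$ in $L^1$. So the limit holds for it as well. The last assertion follows by applying Lemma 5.3 to $F$ and to $u_0$. $\Box$

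\section{Proof of Theorem 2.}
Take $F=\log\sum_{y\sim0}W_{0y}e^{u_0+u_y}$. This is a local observable with $b_F=2$. The frequencies $\pi$ are proportional to the total conductances at the vertices. So, with $\eta=\eta^{\Lambda_r}1_{\Lambda_r}$,
$$\log{\pi(x)\over\pi(\partial)}=F_x^{\Lambda_r}-\log c_\partial,\qquad c_\partial=\la\eta,\psi^{\Lambda_r}\ra=\la\eta,G^{\Lambda_r}\eta\ra.$$
Let $w=\sum_x\eta_x$, which is Gamma$(aE_r,1)$. Lemma 2.1(b) with $\mu=t\eta$ gives $\E(e^{-(t+t^2/2)c_\partial}\mid W)=e^{-tw}$. By (2.1), the conditional law of $c_\partial/w$ is that of $A_w$. Since $E_r\geq r^{d-1}/C$,
$$\log c_\partial-\log(aE_r)=O(r^{-(d-1)/2})\quad\mbox{in probability.}$$
This remains true after tilting by the uniformly integrable densities $\psi_0^{\Lambda_r}$. It contributes $O(r^{-1/2})$ to the normalized sum in Theorem 2. The result now follows from Theorem 1 with $\gamma=\E F(W,u)-\log a$. $\Box$

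\section{Proof of Theorem 3.}
We first show that
$$|x|^{d-2}g(0,x)\rightarrow c_d/\kappa\quad\mbox{in probability.}\eqno(7.1)$$
Put $r=|x|$. Passing to a subsequence, we may assume that $x/r\rightarrow z$. Let $R=\lfloor r/(10d)\rfloor$, $B=B_{4R}$, and $B'=B_{4R}(x)$. Let $\GG$ be the intersection of the translates of $\GG_R$ and $\GG_{4R}$ centered in $B\cup B'$. Then $\Pp(\GG^c)=O(r^{-k})$ for every $k$.

The boxes $B$ and $B'$ are not adjacent, so $g=g-g^{B\cup B'}$ on $B\times B'$. By the Cauchy--Schwarz inequality and Lemma 4.2, on $\GG$ and for $y\in B_R$, $y'\in B_R(x)$,
$$g(y,y')\leq Kr^{2-d},\eqno(7.2)$$
$$|g(0,x)-g(y,y')|\leq Kr^{1-d/2}\big(\|\delta_0-\delta_y\|_B+\|\delta_x-\delta_{y'}\|_{B'}\big).\eqno(7.3)$$
Apply (4.4) to each coordinate of the harmonic map $y\mapsto\delta_y$, for the seminorm $\|\cdot\|_{B_R}$, and sum over the coordinates. With Lemma 4.2 and the Cauchy--Schwarz inequality, this gives
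$$\sum_{e\subset B_{R/4}}\|\nabla\delta(e)\|_{B_R}\leq KR^{d/2}\quad\mbox{on }\GG_R.$$
If $e\subset B_R\cap B_{R/4}(v)$, then $\|\nabla\delta(e)\|_B\leq\|\nabla\delta(e)\|_{B_R(v)}$. Averaging over such $v$ and using stationarity, we get $\E(\|\nabla\delta(e)\|_B;\GG)\leq Cr^{-d/2}$. Hence
$$\E(\|\delta_0-\delta_y\|_B;\,\GG)\leq C|y|r^{-d/2}\quad\mbox{for }y\in B_R,\eqno(7.4)$$
and likewise near $x$.

For small $s>0$, let $f_1,f_2\leq Cs^{-d}$ be smooth probability densities supported within distance $s$ of $0$ and $z$. Lemma 5.1 and polarization give, in probability,
$$\rho^{-2}r^{-2d}\sum_{y,y'}f_1(y/r)f_2(y'/r)m_ym_{y'}\,r^{d-2}g(y,y')\rightarrow\kappa^{-1}\la f_1,(-\Delta)^{-1}f_2\ra.\eqno(7.5)$$
The coefficients of $r^{d-2}g(y,y')$ have a sum tending to $1$. On $\GG$, the differences $r^{d-2}|g(0,x)-g(y,y')|$ are at most $K$ by (7.2). By (7.3) and (7.4), their average over the two supporting balls is $O(s)$ in probability. So, by the Cauchy--Schwarz inequality, the left side of (7.5) differs from $r^{d-2}g(0,x)$ by $O(\sqrt s)+o(1)$ in probability. Letting $s\rightarrow0$ proves (7.1).

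By the representation in Section 2,
$$\Pp(\mbox{the walk ever visits }x)=\E\big(\psi_0\,g(0,x)/g(x,x)\big).\eqno(7.6)$$
The ratio is at most $1$ and $\psi_0$ has a moment of order greater than $1$, so the contribution of $\GG^c$ is negligible. The capacity $1/g(x,x)$ is at most $\sum_{y\in N_x\cap\CC}c_y$ and is therefore tame. By (7.2), $r^{d-2}1_\GG$ times the integrand in (7.6) is uniformly integrable. The environment is mixing by Lemma 2.1(a), so $\E(\psi_0/g(x,x))\rightarrow\E(1/g(0,0))$. Together with (7.1), this proves the first assertion with
$$\lambda=c_d\,\kappa^{-1}\,\E\big(1/g(0,0)\big).$$

For the VRJP there are no holes and $\psi_0$ is tame. Lemma 3.3 and polarization give
$${\rm Cov}(\psi_0,\psi_x)=\E G(0,x)=\E\big(\psi_0\psi_x\,g(0,x)\big).$$
Since $\E\psi_0\psi_x\rightarrow1$, the second assertion follows from (7.1) and (7.2). $\Box$

\begin{center}
{\bf References}
\end{center}
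1. Aidekon, E. (2008). Transient random walks in random environment on a Galton--Watson tree. {\em Probab. Theory Related Fields} {\bf 142}, 525--559.\\
2. Andres, S., Deuschel, J.-D., and Slowik, M. (2015). Invariance principle for the random conductance model in a degenerate ergodic environment. {\em Ann. Probab.} {\bf 43}, 1866--1891.\\
3. Angel, O., Crawford, N., and Kozma, G. (2014). Localization for linearly edge reinforced random walks. {\em Duke Math. J.} {\bf 163}, 889--921.\\
4. Barlow, M. and Deuschel, J.-D. (2010). Invariance principle for the random conductance model with unbounded conductances. {\em Ann. Probab.} {\bf 38}, 234--276.\\
5. Bauerschmidt, R., Crawford, N., and Helmuth, T. (2024). Percolation transition for random forests in $d\geq3$. {\em Invent. Math.} {\bf 237}, 445--540.\\
6. Berger, Q., Legrand, A., Poudevigne, R., and Sabot, C. (2025). A random polymer approach to the weak disorder phase of the vertex reinforced jump process. {\em arXiv} 2503.10209.\\
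7. Biskup, M. and Spohn, H. (2011). Scaling limit for a class of gradient fields with nonconvex potentials. {\em Ann. Probab.} {\bf 39}, 224--251.\\
8. Brox, T. and Rost, H. (1984). Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities. {\em Ann. Probab.} {\bf 12}, 742--759.\\
9. Collevecchio, A. (2006). Limit theorems for reinforced random walks on certain trees. {\em Probab. Theory Related Fields} {\bf 136}, 81--101.\\
10. Delmotte, T. and Deuschel, J.-D. (2005). On estimating the derivatives of symmetric diffusions in stationary random environment, with applications to $\nabla\phi$ interface model. {\em Probab. Theory Related Fields} {\bf 133}, 358--390.\\
11. De Masi, A., Ferrari, P., Goldstein, S., and Wick, W. (1989). An invariance principle for reversible Markov processes. Applications to random motions in random environments. {\em J. Stat. Phys.} {\bf 55}, 787--855.\\
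12. Diaconis, P. (1988). Recent progress on de Finetti's notions of exchangeability. {\em Bayesian Statistics} {\bf 3}, Oxford Univ. Press.\\
13. Disertori, M., Sabot, C., and Tarr\`es, P. (2015). Transience of edge-reinforced random walk. {\em Comm. Math. Phys.} {\bf 339}, 121--148.\\
14. Disertori, M., Spencer, T., and Zirnbauer, M. (2010). Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model. {\em Comm. Math. Phys.} {\bf 300}, 435--486.\\
15. Kipnis, C. and Varadhan, S. R. S. (1986). Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. {\em Comm. Math. Phys.} {\bf 104}, 1--19.\\
16. Naddaf, A. and Spencer, T. (1997). On homogenization and scaling limit of some gradient perturbations of a massless free field. {\em Comm. Math. Phys.} {\bf 183}, 55--84.\\
17. Pemantle, R. (1988). Phase transition in reinforced random walk and RWRE on trees. {\em Ann. Probab.} {\bf 16}, 1229--1241.\\
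18. Poudevigne, R. (2024). Monotonicity and phase transition for the VRJP and the ERRW. {\em J. Eur. Math. Soc.} {\bf 26}; {\em arXiv} 1911.02181.\\
19. Rapenne, V. (2022). About the asymptotic behaviour of the martingale associated with the vertex reinforced jump process on trees and $\Z$. {\em arXiv} 2207.12683.\\
20. Sabot, C. and Tarr\`es, P. (2015). Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. {\em J. Eur. Math. Soc.} {\bf 17}, 2353--2378.\\
21. Sabot, C., Tarr\`es, P., and Zeng, X. (2017). The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs. {\em Ann. Probab.} {\bf 45}, 3967--3986.\\
22. Sabot, C. and Zeng, X. (2019). A random Schr\"odinger operator associated with the vertex reinforced jump process on infinite graphs. {\em J. Amer. Math. Soc.} {\bf 32}, 311--349.\\
23. Tim\'ar, \'A. (2013). Boundary-connectivity via graph theory. {\em Proc. Amer. Math. Soc.} {\bf 141}, 475--480.\\
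24. Zhang, Y. (2012). Large deviations in the reinforced random walk model on trees. {\em arXiv} 1209.6022.

\end{document}
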